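\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}\newcommand{\A}{\mathbb{A}}
\newcommand{\Qab}{\Q^{\mathrm{ab}}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cB}{\mathcal{B}}\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}\newcommand{\cG}{\mathcal{G}}\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}\newcommand{\cO}{\mathcal{O}}\newcommand{\cR}{\mathcal{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\be}{\mathbf{e}}\newcommand{\bff}{\mathbf{f}}\newcommand{\bh}{\mathbf{h}}
\newcommand{\sE}{\mathsf{E}}\newcommand{\sF}{\mathsf{F}}\newcommand{\sH}{\mathsf{H}}
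\newcommand{\sL}{\mathsf{L}}\newcommand{\sM}{\mathsf{M}}\newcommand{\sN}{\mathsf{N}}
\newcommand{\sS}{\mathsf{S}}\newcommand{\sX}{\mathsf{X}}\newcommand{\sY}{\mathsf{Y}}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{On fields of rationality for modular forms of large weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the field of rationality $\Q(f)$ of a newform $f$ when the level is fixed and the weight $k$ tends to infinity. Let $A\ge1$ and $\epsilon>0$, and let $p$ be any prime which is large in terms of $A$ and $\epsilon$. We prove that among the $\asymp k$ newforms of weight $k$, level $2p^2$ and nebentypus of conductor $p^2$, only $O(k^\epsilon)$ generate a field of degree at most $A$ over the maximal abelian extension of $\Q$. The same bound holds at more general levels for the forms whose multiplicities modulo $p$ are less than $p/2$.
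\end{abstract}

\maketitle

\section{Introduction}

\subsection{The weight aspect}

Write $\cF_k(N,\psi)$ for the set of normalized newforms of weight $k$, level $N$ and nebentypus $\psi$, and $\Q(f)$ for the number field generated by the Fourier coefficients $a_n(f)$. Serre \cite[Thm 5]{Se} showed that forms with $[\Q(f):\Q]\le A$ become negligible when $k$ is fixed and $N$ grows through integers prime to a given prime $\ell$. His proof rests on the fact that $a_\ell(f)$ then takes finitely many values. Shin and Templier \cite{ST} extended the theorem to classical groups. Further results in the level aspect are found in \cite{Bi,BPR,SZ,KMRX}.

This method says nothing when $N$ is fixed and $k\to\infty$. There are only $O(k)$ newforms, while even a rational $a_\ell(f)$ has exponentially many possible values. Shin and Templier close their paper by posing the weight aspect as an open problem, already for modular forms \cite[\S6.6]{ST}. The expected answer comes from Maeda's conjecture \cite{HM} and its variants in higher level \cite{Ts,BDDMM}: the newforms without complex multiplication should fall into boundedly many Galois orbits, with Galois groups as large as possible.

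\subsection{Degrees over $\Qab$}

Some elements of $\Q(f)$ are present for local reasons, for instance the values of $\psi$. To discount them we measure degrees over the maximal abelian extension $\Qab$ of $\Q$. Hida \cite{Hi} does likewise with $\Q(\mu_{p^\infty})$ in his study of ordinary forms of fixed weight and growing level. Set
$$\cF_k(N,\psi)^{\le A}:=\{f\in\cF_k(N,\psi):[\Qab\Q(f):\Qab]\le A\}.$$
This set contains every $f$ with $[\Q(f):\Q(\psi)]\le A$. The expectations just recalled suggest the following analogue of Serre's theorem.

\begin{conj}\label{c:weight}
Fix $N$, $\psi$ and $A$. Then $|\cF_k(N,\psi)^{\le A}|=o(k)$ as $k\to\infty$.
\end{conj}

We are not aware of any case of this statement in the literature, even for $A=1$, where it says that $\Q(f)$ is usually not abelian.

\subsection{Main results}

\begin{thm}\label{t:main}
For every $A\in\Z_{\ge1}$ and $\epsilon>0$ there is $p_0(A,\epsilon)$ with the following property. If $p>p_0(A,\epsilon)$ is a prime and $\psi$ is a Dirichlet character of conductor $p^2$, then
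$$|\cF_k(2p^2,\psi)^{\le A}|\ll_{p,A,\epsilon}k^\epsilon\qquad\text{for all }k\ge2 .$$
\end{thm}

Since $|\cF_k(2p^2,\psi)|\sim p(p+1)k/12$ for $k$ of the parity of $\psi$, the theorem gives, for every $A$, infinitely many levels at which Conjecture \ref{c:weight} holds. It involves no average over the weight, and it saves almost the full power of $k$. A power saving is what Serre and Shin--Templier ask for in the level aspect \cite[\S6.2]{ST}.

Theorem \ref{t:main} is deduced from a statement for more general levels, which concerns the single coefficient $a_p(f)$. In \S\ref{sub:forms} we attach to $f$ a multiplicity $m(f)$. Roughly speaking, it counts the twists of weight two forms of level $Np$ which are congruent to $f$ modulo $p$.

\begin{thm}\label{t:general}
Let $p>p_0(A,\epsilon)$. Let $N$ be prime to $p$ and exactly divisible by a prime $q$. Let $\psi$ be a character modulo $Np^2$ whose conductor is divisible by $p^2$ and prime to $q$. Then there are $O_{N,p,A,\epsilon}(k^\epsilon)$ newforms $f\in\cF_k(Np^2,\psi)$ such that
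\begin{enumerate}
\item $[\Qab(a_p(f)):\Qab]\le A$, and
\item $m(f')<p/2$ for every conjugate $f'$ of $f$ over $\Qab$.
\end{enumerate}
\end{thm}

Condition (ii) is automatic when $N=2$ (Lemma \ref{l:mult}). These results fall short of Conjecture \ref{c:weight} in two respects. The prime $p$ has to be large in terms of $A$, and nothing is proved in level one.

We now outline the argument. The number $a_p(f)$ is a Weil $p$-number, and so is its norm to $\Qab$. Inertia at $p$ moves a Weil $p$-number in $\Qab$ only by roots of unity. Playing this rigidity against the $p$-adic variation of $a_p$ is an idea of Hida \cite{Hi}. Here the conjugates of $f$ have unrelated slopes, of size up to $k$, so we need $a_p$ to vary analytically with the \emph{slope}. We show that
$$a_p(f)=\gamma(j)\,z,$$
where $j$ is essentially the integer part of the slope, $\gamma$ is an explicit local factor, and $z$ is a root of an analytic equation $\Xi(k-2,j,z)=0$. The essential point is that $\log\gamma$ and $\Xi$ extend from $j\in\Z$ to a disc of radius almost $p$.

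The slopes $(j_1,\dots,j_d)$ of the conjugates of $f$ are then an integral point on a $p$-adic analytic set. We know almost nothing about $\Xi$. However, near the boundary of the large disc $d\log\gamma$ is bigger than $d\log z$ by a factor close to $p$. This shows that the analytic set contains no algebraic curve of degree less than $p$. Its integral points are then counted by the method of Bombieri--Pila and Pila--Wilkie, in the $p$-adic form due to Cluckers, Comte and Loeser \cite{CCL}.

Explicit matrices for $U_p$ on definite quaternion algebras were used in \cite{WXZ,LWX} to find the valuations of $a_p$ for wildly ramified characters. Our analysis belongs to that circle of ideas, but it concerns the unit part of $a_p$.

\subsection{Organization}

Section \ref{s:diff} sets up an algebra of difference operators which acts on all symmetric powers at once. Section \ref{s:local} is purely local and produces the factor $\gamma$. In Section \ref{s:global} we construct $\Xi$ and bound $m(f)$. Section \ref{s:sparse} counts integral points, and Section \ref{s:growth} completes the proofs.

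\subsection{Notation and convention}

\begin{itemize}
\item $p\ge47$ is a prime, $v(p)=1$, $|p|=p^{-1}$, and $\omega:=p^{-1/(p-1)}$. An embedding $\overline\Q\subset\C_p$ is fixed.
\item $L$ is a sufficiently large finite Galois extension of $\Q_p$, with integers $\cO$ and residue field $\F\ne\F_p$.
\item $\mu\subset\Z_p^\times$ is the group of $(p-1)$-th roots of unity.
\item $\chi$ is a character of $\Z_p^\times$ of conductor $p^2$, and $\varpi:=\frac1{p-1}\sum_{\lambda\in\mu}\lambda^{-1}\chi(1-p\lambda)$. By Stickelberger's theorem $|\varpi|=\omega$.
\item $\kappa:=k-2$, and $V_\kappa=\mathrm{Sym}^\kappa L^2$ has the basis $v_j=X^jY^{\kappa-j}$, $0\le j\le\kappa$.
\item $\be,\bff,\bh$ is the standard basis of $\mathfrak{sl}_2$. Thus $\be v_j=(\kappa-j)v_{j+1}$, $\bff v_j=jv_{j-1}$ and $\bh v_j=(2j-\kappa)v_j$. We put $n(b)=\exp(b\be)$, $\bar n(b)=\exp(b\bff)$ and $t=\diag(p,1)$.
\item In Sections \ref{s:diff}--\ref{s:sparse}, $O(\delta)$ denotes an element of $p$-adic norm at most $\delta$, with no implied constant. The norm of a matrix is the maximum of the norms of its entries.
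\end{itemize}

\section{Difference operators in the slope variable}\label{s:diff}

\subsection{The algebra $\cA_\rho$}

Put $R:=\omega^8p$. Let $\cR$ be the Tate algebra over $L$ of functions of two variables $|\kappa|\le1$ and $|j|\le R$, with its multiplicative Gauss norm. Thus $\|pj\|=\omega^8$. Call $(\kappa,j)\in\Z^2$ \emph{classical} if $0\le j\le\kappa$. An element of $\cR$ is determined by its values at classical points. This remains true if we prescribe $\kappa$ and $j$ modulo $p-1$ and require $j$ and $\kappa-j$ to be large. We use this density freely.

For $\rho\ge1$ let $\cA_\rho$ consist of the sums $a=\sum_{n\in\Z}\sS^na_n$ with $a_n\in\cR$ and $\|a_n\|\rho^{|n|}\to0$, subject to
\begin{equation}\label{e:boundary}
a_n(\kappa,j)=0\quad\text{if $(\kappa,j)$ is classical and $(\kappa,j+n)$ is not.}
\end{equation}
Give it the norm $\|a\|_\rho=\max\|a_n\|\rho^{|n|}$ and the product $(ab)_n(j)=\sum_la_{n-l}(j+l)b_l(j)$. This Banach algebra acts on every $V_\kappa$ by $av_j=\sum_na_n(\kappa,j)v_{j+n}$, and it acts faithfully on their sum. Note that \eqref{e:boundary} makes $a_1$ divisible by $\kappa-j$. For $a\in\cR$ and $n\in\Z$ we have $\|a(j+n)-a(j)\|\le|n|_p\|a\|/R$, whence
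\begin{equation}\label{e:comm}
\|ab-ba\|_\rho\le R^{-1}\|a\|_\rho\|b\|_\rho\qquad(a,b\in\cA_\rho).
\end{equation}

The operators $p\be$, $p\bff$, $p\bh$ on $V_\kappa$ are given by
$$\sE=\sS\cdot p(\kappa-j),\qquad\sF=\sS^{-1}\cdot pj,\qquad\sH=p(2j-\kappa).$$
They are $O(\omega^3)$ for $\rho=\omega^{-5}$ and $O(\omega^8)$ for $\rho=1$. Hence the exponential series converge, and $1+pM_2(\Z_p)$ acts on all $V_\kappa$ through a continuous homomorphism into the elements $1+O(\omega^3)$ of $\cA_{\omega^{-5}}$.

\subsection{Diagonalization}

\begin{lem}\label{l:diag}
Let $\vartheta_0,\dots,\vartheta_{p-1}\in\cO$ be such that $\vartheta_i-\vartheta_{i'}$ does not reduce into $\F_p$ for $i\ne i'$. Let $\sL=\diag(j+\vartheta_i)+O(\omega^2)$ in $M_p(\cA_{\omega^{-5}})$. Then there are $G=1+O(\omega^2)$ in $M_p(\cA_1)$ and $\lambda_i=O(\omega^2)$ in $\cR$ with
$$G^{-1}\sL G=\diag(j+\vartheta_i+\lambda_i).$$
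\end{lem}

\begin{proof}
If $\sL=\Lambda+Q$ and $[\Lambda,Y]=-Q'$ with $\|Y\|<1$, then
\begin{equation}\label{e:step}
(1+Y)^{-1}\sL(1+Y)=\Lambda+(1+Y)^{-1}(Q-Q'+QY).
\end{equation}

First take $\Lambda=\diag(j+\vartheta_i)$. The bracket with $\Lambda$ multiplies the coefficient of $\sS^n$ in the $(i',i)$ entry by $n+\vartheta_{i'}-\vartheta_i$. This is a unit unless $i=i'$ and $p\mid n$, in which case we call the coefficient resonant. Let $Q'$ be the non-resonant part of $Q$. We can solve for $Y$ with $\|Y\|=\|Q'\|$, and \eqref{e:step} multiplies the norm of the non-resonant part by at most $\omega^2$. After iterating and passing to the limit we may assume that $Q$ is resonant.

The resonant terms are removed by a quadratically convergent iteration, as in KAM theory. From now on the $\sS^0$ part of $Q$ is always absorbed into $\Lambda$, so $\Lambda=\diag(j+\vartheta_i+\lambda_i)$ with $\lambda_i=O(\omega^2)$. The bracket with $\Lambda$ multiplies the coefficient of $\sS^n$ in the $(i,i)$ entry by $n+\lambda_i(j+n)-\lambda_i(j)$, which is $n$ times a unit of norm one.

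Put $\rho_l=\omega^{-2^{-l}}$. Only the $\sS^n$ with $|n|\ge p$ occur in $Q$, so $\|Q\|_{\rho_0}\le\omega^{4p}\le p^{-4}$. Suppose that $\|Q\|_{\rho_l}\le p^{-2l-4}$, and take $Q'=Q$. For $n\ge1$ we have
$$|n|_p^{-1}(\rho_{l+1}/\rho_l)^n\le n\,\omega^{n2^{-l-1}}\le p^{l+2}.$$
Hence $\|Y\|_{\rho_{l+1}}\le p^{-l-2}$, and the new $Q$ satisfies $\|Q\|_{\rho_{l+1}}\le p^{-3l-6}\le p^{-2(l+1)-4}$. The product of the matrices $1+Y$ converges in $M_p(\cA_1)$. Every step preserves \eqref{e:boundary}.
\end{proof}

\begin{lem}\label{l:perm}
Let $\lambda,\lambda'$ be analytic functions of norm less than one on $|j|\le R$. Let $\tau$ be a permutation of a finite set of integers such that $\tau(j)+\lambda(\tau(j))=j+\lambda'(j)$. Then $\tau$ is the identity.
\end{lem}

\begin{proof}
By the contraction principle $\tau(j)=j+\phi(j)$ for an analytic $\phi$ on the disc with $\|\phi\|<1$. Put $\Delta a:=a\circ\tau-a$. Then $\Delta a$ is $\phi$ times a function of norm at most $\|a\|/R$. So $\Delta^nj=\phi b_n$ with $b_1=1$ and $\|b_n\|\le R^{1-n}$. If $e$ is the order of the permutation, then on the given set
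$$0=\tau^e(j)-j=e\,\phi(j)\sum_{n\ge1}\frac1n\binom{e-1}{n-1}b_n(j).$$
The sum is a unit because $R>2$. Hence $\phi(j)=0$.
\end{proof}

\section{The intertwining operator in conductor $p^2$}\label{s:local}

\subsection{Two models of an induced representation}\label{sub:models}

Let $I\subset GL_2(\Z_p)$ be the group of matrices which are upper triangular modulo $p$. Let $I_1$ be its pro-$p$ radical and $T=\diag(\mu,\mu)$. Let $K_1\subset I$ be the subgroup of matrices which are upper triangular modulo $p^2$, and put
$$K_2:=tK_1t^{-1}=T\cdot(1+pM_2(\Z_p)).$$
Evaluating $\chi$ on the lower right entry gives a character of each $K_s$. Define
$$M_s:=\{\phi:I\to V_\kappa:\ \phi(gu)=\chi(u)^{-1}u^{-1}\phi(g)\text{ for }u\in K_s\},\qquad s=1,2,$$
with $I$ and its Lie algebra acting by left translation. Below, $b$ and $c$ run over $\mu\cup\{0\}$. The formula
$$(J\phi)(g)=\sum_bn(b)\phi(gn(b))$$
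defines an $I$-map $J:M_2\to M_1$. It is an isomorphism. Indeed $M_s=(\mathrm{Ind}_{K_s}^I\chi)\otimes V_\kappa$, and $J$ acts on the first factor by the Fourier matrix $(\chi(1+pbc)^{-1})_{c,b}$.

As coordinates we take the function $c\mapsto t\phi(\bar n(pc))$ on $M_1$, and the function $b\mapsto\phi(n(b))$ on $M_2$. In both cases $I$ acts by matrices over $\cO[K_2]$. We expand these functions in the $\cO$-bases
$$u_i=c^{p-1-i}\ \ (s=1),\qquad u_i=b^i\ \ (s=2,\ i<p-1),\qquad u_{p-1}=b^{p-1}-1\ \ (s=2),$$
where $0\le i\le p-1$. So each $M_s$ is identified with $V_\kappa^{\oplus p}$, with basis $u_iv_j$. In both models $\diag(\lambda_1,\lambda_2)\in T$ acts on $u_iv_j$ by
\begin{equation}\label{e:T}
\chi(\lambda_2)\lambda_2^\kappa(\lambda_1/\lambda_2)^{j-i}.
\end{equation}

Put $x:=pj/\varpi\in\cR$, so that $\|x\|=\omega^7$. The rest of this section proves the following.

\begin{prop}\label{p:local}
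There are $G_1,G_2\in M_p(\cA_1)$ and $g,g_1,\dots,g_{p-1}\in\cR$, all of the form $1+O(\omega^2)$, such that the following hold for every $\kappa\ge0$.
\begin{enumerate}
\item $G_s$ commutes with the action of $T$ on $M_s$.
\item $G_1^{-1}JG_2$ sends $u_iv_j$ to $\gamma_i(j)u_iv_j$ with $\gamma_i(j)\in L^\times$. Writing $\gamma:=\gamma_{p-1}$, we have
$$\gamma_{i-1}(j)=-\frac{\varpi}{i}\,g_i(\kappa,j)\,\gamma_i(j),\qquad\gamma(j+1)=p\,g(\kappa,j)\,\gamma(j).$$
\item $\displaystyle\log g=\sum_{n\ge1}\binom{2n}{n}\frac{(-x)^n}{n}+O(\omega^{p-18})$.
\end{enumerate}
\end{prop}

The scalars $\gamma_i(j)$ also depend on $\kappa$. We never estimate the entries of $J$. Instead we find an operator which $J$ intertwines and which is nearly diagonal in both models.

\subsection{Operators which are nearly diagonal}

Define elements of $\cO[I]$ by
$$\sX:=\frac1{p-1}\sum_{\lambda\in\mu}\lambda^{-1}n(\lambda),\qquad\sY:=\frac1{p-1}\sum_{\lambda\in\mu}\lambda^{-1}\bar n(p\lambda).$$
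Let $\partial$ be the derivative on polynomials of degree less than $p$ in $b$ or in $c$.

\begin{lem}\label{l:formulas}
The following operators are given by elements of $M_p(\cA_{\omega^{-5}})$. On $M_1$,
\begin{gather*}
\be=\sE+c\sH-c^2\sF,\qquad p\bh=\sH-2c\sF,\qquad p^2\bff=\sF,\\
\sX=\varpi c+\be+O(|p|\omega^3),\qquad\sY=-\partial+O(\omega^3).
\end{gather*}
On $M_2$,
\begin{gather*}
p\be=\sE,\qquad p\bh=\sH+2b\sE,\qquad p\bff=\sF-b\sH-b^2\sE,\\
\sX=-\partial+O(\omega^3),\qquad\sY=-\varpi b+p\bff+O(|p|\omega^3).
\end{gather*}
\end{lem}

\begin{proof}
The Lie algebra acts on the coordinate $b$ through conjugation by $n(b)^{-1}$, and on the coordinate $c$ through conjugation by $t\bar n(pc)^{-1}$. This gives the first line in each case.

On $M_2$ the element $n(\lambda)$ replaces $b$ by $b-\lambda$ modulo $p$, up to a factor $1+O(\omega^3)$. The formula for $\sX$ follows from Taylor's formula over $\F_p$.

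The element $\bar n(p\lambda)$ acts on the coordinate $b$ by $\chi(1+p\lambda b)\exp(\lambda Z)$, where $Z=p\bff=O(\omega^3)$. Thus
$$\sY=\sum_{n\ge0}s_n\frac{Z^n}{n!},\qquad s_n=\frac1{p-1}\sum_\lambda\lambda^{n-1}\chi(1+p\lambda b).$$
Here $s_0=-\varpi b$ and $s_1\equiv1\pmod p$. For $2\le n<p$, Stickelberger's theorem gives $|s_n|\le\omega^{p-n}$. For $n\ge p$ we have $\|Z^n/n!\|\le\omega^{2n+1}$. So all terms with $n\ge2$ are $O(|p|\omega^3)$.

On $M_1$ the roles are exchanged: $\bar n(p\lambda)$ translates $c$, and $n(\lambda)$ acts by $\chi(1-p\lambda c)\exp(\lambda\be)$.
\end{proof}

Consider the two operators
\begin{equation}\label{e:N}
\sM:=\frac{\sX\sY}{\varpi},\qquad
\sN:=\frac1{p\varpi}\Bigl(\frac\varpi2(p\bh+p\kappa)+\frac14(p\bh)^2+\sX\cdot p^2\bff+p\be\cdot\sY\Bigr).
\end{equation}
They commute with $T$ and are intertwined by $J$.

\begin{lem}\label{l:NM}
In both models $\sM=\diag(i+1)+O(\omega^2)$ and $\sN=j+O(\omega^2)$ in $M_p(\cA_{\omega^{-5}})$.
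\end{lem}

\begin{proof}
Up to $O(\omega^2)$, the operator $\sM$ is $-c\circ\partial$ on $M_1$ and $\partial\circ b$ on $M_2$. Both send $u_i$ to $(i+1)u_i$ modulo $p$. (On $M_2$ note that $bu_{p-1}=0$.)

The Casimir relation on $V_\kappa$ reads
\begin{equation}\label{e:casimir}
\tfrac14(p\bh)^2+p^2\be\bff=\tfrac14p^2\kappa(\kappa+2)+\tfrac p2\cdot p\bh=O(|p|\omega^3).
\end{equation}
Compute modulo $O(|p|\omega^3)$. On $M_2$ we have $\sX\cdot p^2\bff\equiv0$ and $p\be\cdot\sY\equiv-\varpi b\sE+p^2\be\bff$. Hence
$$p\varpi\sN\equiv\tfrac\varpi2(\sH+2b\sE+p\kappa)-\varpi b\sE=p\varpi j.$$
On $M_1$ we have $p\be\cdot\sY\equiv0$ and $\sX\cdot p^2\bff\equiv\varpi c\sF+p^2\be\bff$, with the same result.
\end{proof}

\subsection{Proof of Proposition \ref{p:local}}

Choose $\vartheta\in\cO$ with reduction outside $\F_p$. Apply Lemma \ref{l:diag} to $\sL=\sN+\vartheta\sM$ in each model, and call the resulting matrices $G_1$ and $G_2$. Then $G_s(u_iv_j)$ is an eigenvector of $\sL$ on $M_s$ with eigenvalue $j+\vartheta(i+1)+\lambda_i^{(s)}(\kappa,j)$. These eigenvalues are distinct, and their reductions determine $i$.

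It follows that $G_s(u_iv_j)$ is an eigenvector of $T$. Being congruent to $u_iv_j$, it has the character \eqref{e:T}. This is (i). It also follows that $G_1^{-1}JG_2$ sends $u_iv_j$ to a multiple of $u_iv_{\tau_i(j)}$, for permutations $\tau_i$ of $\{0,\dots,\kappa\}$. These are trivial by Lemma \ref{l:perm}, which defines $\gamma_i(j)$.

For an operator $a$ built from $I$ and its Lie algebra, let $a^{(s)}_{i',i,n}\in\cR$ be the coefficient of $\sS^n$ in the $(i',i)$ entry of $G_s^{-1}aG_s$. When $(\kappa,j)$ and $(\kappa,j+n)$ are classical,
\begin{equation}\label{e:intertwine}
a^{(1)}_{i',i,n}=\frac{\gamma_{i'}(j+n)}{\gamma_i(j)}\,a^{(2)}_{i',i,n}.
\end{equation}
From here on norms are taken in $\cA_1$. Lemma \ref{l:formulas} gives
$$\sX^{(1)}_{i-1,i,0}=\varpi(1+O(\omega^2)),\qquad\sX^{(2)}_{i-1,i,0}=-i+O(\omega^2).$$
Using also \eqref{e:comm}, and the divisibility of coefficients of $\sS^1$ by $\kappa-j$, we get
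$$\be^{(1)}_{i,i,1}=p(\kappa-j)(1+O(\omega^2)),\qquad(p\be)^{(2)}_{i,i,1}=p(\kappa-j)(1+O(R^{-1})).$$
Now (ii) follows from \eqref{e:intertwine}. We also obtain
\begin{equation}\label{e:e-entry}
\be^{(1)}_{p-1,p-1,1}=-g\cdot pj+O(|p|).
\end{equation}
By (ii), the ratio in \eqref{e:intertwine} extends to a unit of $\cR$ of norm $\omega^{(p-1)n+i-i'}$. By density \eqref{e:intertwine} is then an identity in $\cR$.

It remains to prove (iii). Write $\langle a\rangle:=a^{(s)}_{p-1,p-1,0}$, which does not depend on $s$. We claim that
\begin{equation}\label{e:square}
\langle(p\bh)^2\rangle=\langle p\bh\rangle^2+O(\omega^{p-2}).
\end{equation}
The difference is a sum of products of two off-diagonal coefficients of $p\bh$, with opposite values of $(n,i'-i)$. As $\bh$ commutes with $T$, such a coefficient vanishes unless $n\equiv i'-i\pmod{p-1}$. For $(n,i'-i)\ne(0,0)$ this congruence forces $|(p-1)n+i-i'|\ge p-2$. So for one of the two factors the exponent $(p-1)n+i-i'$ is at least $p-2$. Since $p\bh$ is integral in both models, \eqref{e:intertwine} shows that this factor is $O(\omega^{p-2})$ in the first model. The claim follows.

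Put $y:=\langle p\bh\rangle/2\varpi=O(\omega^7)$. The operator $\sX\cdot p^2\bff$ is $O(|p|)$ on $M_2$, and $p\be\cdot\sY$ is $O(|p|)$ on $M_1$. Moreover $\langle\sN\rangle=j+O(\omega^2)$ by Lemma \ref{l:NM} and \eqref{e:comm}. So \eqref{e:N} and \eqref{e:square} give
$$y+y^2=x+O(\omega^{p-4}).$$
Hence $y=xC(-x)+O(\omega^{p-4})$, where $C(x)=1+xC(x)^2$ is the generating series of the Catalan numbers.

On $M_1$ we have $G_1^{-1}(p^2\bff)G_1=\sF+O(|p|)$ by \eqref{e:comm}. With \eqref{e:e-entry} this gives $\langle p^2\be\bff\rangle=-g\cdot(pj)^2+O(|p|)$. Inserting this and \eqref{e:square} in \eqref{e:casimir}, we find
$$gx^2=y^2+O(\omega^{p-4}).$$
As $\|x^2\|=\omega^{14}$, we conclude that $g=C(-x)^2+O(\omega^{p-18})$. Part (iii) follows from the classical expansion $2\log C(x)=\sum_{n\ge1}\binom{2n}{n}x^n/n$. \qed

\section{Eigenvalues of $U_p$ on quaternionic forms}\label{s:global}

\subsection{Quaternionic forms and their multiplicities}\label{sub:forms}

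Let $N$ and $q$ be as in Theorem \ref{t:general}. Let $B$ be the quaternion algebra over $\Q$ ramified at $q$ and $\infty$. Let $K^p\subset B^\times(\A^{\infty,p})$ be maximal compact at $q$ and of type $\Gamma_1(N/q)$ elsewhere. Put $\mathcal X:=B^\times\backslash B^\times(\A^\infty)/K^p$. For a module $V$ over an open compact subgroup $K\subset GL_2(\Q_p)$, set
$$S(K,V):=\{\phi:\mathcal X\to V:\ \phi(xu)=u^{-1}\phi(x)\text{ for }u\in K\}.$$
Then $S(K_s,\chi\otimes V_\kappa)=S(I,M_s)$. The formula $(\Pi\phi)(x)=t\phi(xt)$ defines an isomorphism $\Pi:S(I,M_1)\to S(I,M_2)$, and
$$U_p=J\circ\Pi\quad\text{on }S(I,M_1).$$

Take $\chi$ to correspond to the $p$-part of $\psi$. By the Jacquet--Langlands correspondence (see \cite{Bu}), the newforms $f\in\cF_k(Np^2,\psi)$ give linearly independent Hecke eigenvectors in $S(I,M_1)\otimes\overline\Q_p$, with $U_p$-eigenvalue $a_p(f)$. Other normalizations replace $a_p(f)$ by its complex conjugate or multiply it by a root of unity, which would not affect what follows.

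The stabilizers of $I$ on $\mathcal X$ are finite of order prime to $p$. Hence $M\mapsto S(I,M)$ is represented by a finitely generated projective $\cO[[I]]$-module. This module decomposes according to the finitely many systems $\fm$ of mod $p$ eigenvalues of the Hecke operators away from $Np$. The indecomposable projective modules are induced from characters of $T$. So there are characters $\theta_1,\dots,\theta_m$ of $T$ such that, functorially in $M$,
\begin{equation}\label{e:proj}
S(I,M)_\fm\simeq M^{\theta_1}\oplus\dots\oplus M^{\theta_m},\qquad m=m(\fm):=\dim S(I_1,\F)_\fm.
\end{equation}
Here $M^\theta$ denotes the $\theta$-eigenspace. If $f$ belongs to $\fm$ we put $m(f):=m(\fm)$.

\begin{lem}\label{l:mult}
If $N=2$ then $m(\fm)\le(p+23)/3<p/2$ for every $\fm$.
\end{lem}

\begin{proof}
We have $S(I_1,\F)=\bigoplus_\theta S(I,\bar\theta)$, over the characters $\theta$ of $T$. The Hurwitz order has class number one and its units modulo $\pm1$ form the group $A_4$. So $\dim S(I,\bar\theta)$ is at most the number of orbits of $A_4$ on $\mathbb P^1(\F_p)$, which is at most $(p+23)/12$. It suffices to show that $\fm$ occurs for at most four $\theta$.

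The characters $\theta$ are in bijection with pairs $(a,b)$, $0\le a,b\le p-2$. The systems in $S(I,\bar\theta)$ are twists by $\varepsilon^a$ of those of weight two forms (possibly Eisenstein) of level $2p$ and character $\varepsilon^b$, where $\varepsilon$ is the mod $p$ cyclotomic character. Such a form is congruent to a form of level $2$ and weight $b+2$, or to the twist by $\varepsilon^b$ of one of weight $p+1-b$ \cite[\S3]{AS}. By the theorems of Deligne and Fontaine \cite[Thms 2.5, 2.6]{Ed}, the Galois representation of $\fm$ has semisimplified restriction to inertia at $p$ equal to one of
$$\varepsilon^{a+b+1}\oplus\varepsilon^a,\qquad\varepsilon^{a+b}\oplus\varepsilon^{a+1},\qquad\varepsilon^a\otimes(\varepsilon_2^{b+1}\oplus\varepsilon_2^{p(b+1)}).$$
Here $\varepsilon_2$ is a fundamental character of level two. A given representation has each shape for at most two pairs $(a,b)$, and the third shape excludes the first two.
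\end{proof}

\subsection{An analytic equation for the eigenvalues}

Let $\cB:=\cR\langle z,p/z\rangle$ be the ring of functions on $|\kappa|\le1$, $|j|\le R$, $|p|\le|z|\le1$.

\begin{prop}\label{p:spectral}
For each $\fm$ and each pair of residue classes modulo $p-1$ there is $\Xi\in\cB$ with the following properties, where $m=m(\fm)$.
\begin{enumerate}
\item The zero locus of $\Xi$ is finite over the $(\kappa,j)$-bidisc. Over any point of the bidisc with values in a complete field, $\Xi$ has at most $2m$ zeros.
\item Every eigenvalue of $U_p$ on $S(I,M_1)_\fm$ has the form $\gamma(j)z$, where $(\kappa,j)$ is classical and $\Xi(\kappa,j,z)=0$ for the $\Xi$ attached to the classes of $\kappa$ and $j$. Its eigenspace has dimension at most $6m$.
\end{enumerate}
\end{prop}

\begin{proof}
In the coordinates of \S\ref{sub:models}, $\Pi$ and $\Pi^{-1}$ are given by matrices over $\cO[K_2]$ which do not depend on $\kappa$. The inclusion of the summand \eqref{e:proj} and the projection to it are matrices over $\cO[[I]]$. So on \eqref{e:proj} the maps $\Pi^{\pm1}$ are matrices over $\cO[[K_2]]$ which do not depend on $\kappa$. Recall that $1+pM_2(\Z_p)$ acts by $1+O(\omega^3)$ in $\cA_1$, and that $T$ acts on $v_j$ by scalars which depend only on $\kappa$ and $j$ modulo $p-1$. By Proposition \ref{p:local}(i), $U_p$ is conjugate to
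$$(G_1^{-1}JG_2)\cdot\cG,\qquad\cG:=G_2^{-1}\Pi G_1.$$
The matrices $\cG^{\pm1}$ are integral. The first factor is diagonal, with
$$v(\gamma_i(j))=v(\gamma(0))+j+1-\tfrac{i}{p-1}.$$
Hence every eigenvalue is $\gamma(j)z$ for some $0\le j\le\kappa$ and $|p|\le|z|\le1$.

Fix the classes of $\kappa$ and $j$. Let $\cI$ be the set of triples $\alpha=(l,i,n)$, with $n\in\Z$, such that the character \eqref{e:T} of $u_iv_{j+n}$ is $\theta_l$. The triples with given $n$ form the \emph{block} $n$, of size at most $2m$. Put $\ell_\alpha:=n+1-\frac i{p-1}\in[n,n+1]$.

The above description extends $\cG$ to an $\cI\times\cI$ matrix over $\cR$ whose entries tend to zero uniformly away from the diagonal. It has the form $\cG_0+O(\omega^2)$, where $\cG_0$ is constant and block diagonal, and its blocks are invertible over $\cO$. By Proposition \ref{p:local}(ii), the ratios $\gamma_i(j+n)/\gamma(j)$ extend to a diagonal matrix $\cD$ over $\cR$. Its entries are $d_\alpha(1+O(\omega^2))$, with constants $d_\alpha$ of valuation $\ell_\alpha$. By \eqref{e:boundary}, an eigenvector with eigenvalue $\gamma(j)z$, extended by zero, lies in the kernel of
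$$\cG-z\cD^{-1}.$$

Divide the rows with $n\ge2$ by $-z/d_\alpha$. They become rows of the identity matrix up to $O(\omega^2)$. The rows with $n\le-2$ are those of $\cG_0$ up to $O(\omega^2)$. So the submatrix on $|n|\ge2$ has an integral inverse over $\cB$, and its coupling to the three middle blocks is $O(\omega^2)$. Eliminating the unknowns with $|n|\ge2$ leaves a square matrix on the blocks $-1,0,1$, of the form
$$\cG_0+O(\omega^2)-z\cD^{-1}.$$
Let $\Xi$ be its determinant. Then (ii) holds.

To prove (i), work on the circle $v(z)=\tau$, where $\tau\in\{0,1\}$. Divide the rows with $\ell_\alpha>\tau$ by $-z/d_\alpha$. The matrix becomes integral, and its reduction is block diagonal and independent of $(\kappa,j)$. Hence on this circle
$$\Xi=\prod_{\ell_\alpha>\tau}(-z/d_\alpha)\cdot\bigl(Q_\tau(z/p^\tau)+O(\omega)\bigr),$$
where $Q_\tau$ is a polynomial over $\cO$ of degree at most $\#\{\alpha:\ell_\alpha=\tau\}$.

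The reduction of $Q_\tau$ is not zero. Indeed, a block with all $\ell_\alpha\le\tau$ contributes a factor with unit constant term, a block with all $\ell_\alpha\ge\tau$ contributes one with unit leading coefficient, and every block is of one of these kinds. It follows that on the zero locus of $\Xi$ the reductions of $z$ and $p/z$ are algebraic over $\F$. So the zero locus is finite over the bidisc by \cite[6.3.5, Thm 1]{BGR}.

By the theory of Newton polygons, the number of zeros in a fibre is at most $\#\{\alpha:0\le\ell_\alpha\le1\}$. The pairs $(i,n)$ which occur here are $(i,0)$ for $0\le i\le p-1$, together with $(0,-1)$ and $(p-1,1)$. Among them $n-i$ takes each value modulo $p-1$ at most twice. So the number is at most $2m$.
\end{proof}

\section{Sparsity of integral points}\label{s:sparse}

\subsection{The analytic set}\label{sub:set}

Write $\log g=\sum_nc_n(\kappa)j^n$, and define
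$$\Sigma(\kappa,j):=\sum_nc_n(\kappa)\frac{B_{n+1}(j)-B_{n+1}(0)}{n+1}$$
with the Bernoulli polynomials $B_n(j)$. Bernoulli numbers have absolute value at most $p$, and those of index less than $p-1$ are integral. So $\Sigma$ converges for $|j|\le\omega R$, and there $\Sigma':=\partial\Sigma/\partial j=\log g+O((\omega R)^{-1})$. By Proposition \ref{p:local}(iii),
\begin{equation}\label{e:Sigma}
\Sigma'=\sum_{n=1}^{p-2}b_nx^n+O(\omega^{p-18}),\qquad b_n=\frac{(-1)^n}{n}\binom{2n}{n}.
\end{equation}
Note that $b_n$ is a unit for $n<p/2$.

Let $L'$ be the compositum of all extensions of $L$ of degree less than $p$. It is a finite Galois extension of $\Q_p$. Fix an integer $M\ge1$ which kills the roots of unity in $L'$, and for which $\exp(M\Sigma)$ converges on $|j|\le\omega R$. At classical points,
\begin{equation}\label{e:gammaM}
\gamma(j)^M=\gamma(0)^Mp^{jM}\exp(M\Sigma(\kappa,j)).
\end{equation}

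For $c\in\mu$ choose $\sigma_c$ in the inertia group of $\Q_p$ which raises $p$-th roots of unity to the power $c$, with $\sigma_1=1$. Then $\sigma_c\varpi=c\varpi$. A superscript $c$ will mean that $\sigma_c$ is applied to the coefficients of a power series.

Let $d\ge1$. Let $\Xi_1,\dots,\Xi_d$ be series from Proposition \ref{p:spectral}, each attached to some $\fm$ with $m(\fm)<p/2$. For $\kappa\in\Z_p$ and $w=(w_c)\in(L'^\times)^\mu$, let $\widetilde X_{\kappa,w}$ be the affinoid space over $\C_p$ with coordinates
$$|j_r|\le\omega R,\qquad|p|\le|z_{r,c}|\le1\qquad(1\le r\le d,\ c\in\mu)$$
and equations
\begin{equation}\label{e:X}
\Xi_r^c(\kappa,j_r,z_{r,c})=0,\qquad\Phi_c=w_c\Phi_1,\qquad\text{where }\ \Phi_c:=\prod_{r=1}^dz_{r,c}^M\exp(M\Sigma^c(\kappa,j_r)).
\end{equation}
It is finite over the polydisc in $(j_1,\dots,j_d)$. Let $X_{\kappa,w}\subset\Z_p^d$ be the set of $(j_r)$ which lift to a point with all $z_{r,c}\in L'$. These sets form a subanalytic family.

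\subsection{Absence of curves of small degree}

\begin{prop}\label{p:nocurve}
Suppose that $p>9d+18$. An algebraic curve $Z\subset\A^d$ of degree less than $p$ contains only finitely many points of $X_{\kappa,w}$.
\end{prop}

\begin{proof}
Suppose otherwise. Then the preimage of $Z$ in $\widetilde X_{\kappa,w}$ has a one-dimensional irreducible component $Y$ with a point above $\Z_p^d$. Consider the function $\max_r|j_r|$ on the connected Berkovich space of $Y$. It takes a value at most $1$. It also takes the value $\omega R$. For if not, the reduction of $Y$ would be finite over a point, and $Y$ would have dimension zero.

So there is a point $\xi$ of $Y$ at which this function equals some $R_1\in(\omega^2R,\omega R)$ with $R_1\notin p^\Q$. After renumbering, $|j_1(\xi)|=R_1$.

Let $\cH$ be the completed residue field at $\xi$, and $\cH_0$ the closure of $\C_p(j_1)$ in it. Then $\cH_0$ is the field of Laurent series in $j_1$ which converge at radius $R_1$. Adjoining $j_2,\dots,j_d$ gives an extension of degree at most $\deg Z<p$. Adjoining each $z_{r,c}$ in turn gives an extension of degree less than $p$, by Proposition \ref{p:spectral}(i). Hence $e:=[\cH:\cH_0]$ is prime to $p$.

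The residue field of $\cH_0$ is algebraically closed and its value group is $p^\Q R_1^\Z$. So $\cH$ is the field of Laurent series in $j_1^{1/e}$. In particular the derivation $\delta=j_1\,d/dj_1$ satisfies $|\delta a|\le|a|$ for all $a\in\cH$. Distinct monomials have distinct absolute values. Therefore, for some $\alpha_r\in\C_p$ with $|\alpha_r|\le1$ and $\alpha_1=1$,
\begin{equation}\label{e:linear}
|j_r-\alpha_rj_1|<R_1,\qquad|\delta j_r-\alpha_rj_1|<R_1.
\end{equation}

Take logarithmic derivatives in \eqref{e:X}. The quantity
$$\sum_r(\Sigma^c)'(\kappa,j_r)\,\delta j_r+\sum_r\frac{\delta z_{r,c}}{z_{r,c}}$$
does not depend on $c$, and its second sum is $O(1)$. Put $x_r=pj_r/\varpi$. By \eqref{e:Sigma} we have $(\Sigma^c)'(\kappa,j_r)=\sum_nb_nc^{-n}x_r^n+O(\omega^{p-18})$. Multiply by $c^n$ and sum over $c\in\mu$. For $1\le n\le d$ this gives
\begin{equation}\label{e:upper}
\Bigl|\sum_rx_r^n\,\delta j_r\Bigr|\le\max(1,\omega^{p-18}R_1)=\omega^{p-18}R_1.
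\end{equation}

On the other hand, the nonzero residues of the $\alpha_r$ occur with multiplicities less than $p$, and there is at least one. By Vandermonde's determinant, $\sum_r\alpha_r^{n+1}$ is a unit for some $1\le n\le d$. For this $n$, \eqref{e:linear} shows that the left side of \eqref{e:upper} equals $|x_1|^nR_1$, which exceeds $\omega^{9d}R_1$. This contradicts $p>9d+18$.
\end{proof}

\subsection{Counting}

We quote the $p$-adic form of the determinant method.

\begin{thm}[{\cite[\S4.1]{CCL}}]\label{t:CCL}
For $n\ge1$ and $\eta>0$ there is an integer $D(n,\eta)$, independent of $p$, with the following property. For every subanalytic family of subsets of $\Z_p^n$ of dimension less than $n$, there is a constant $C$ such that, for each member of the family and each $H\ge1$, its points in $\Z^n\cap[-H,H]^n$ lie on at most $CH^\eta$ hypersurfaces of degree at most $D(n,\eta)$.
\end{thm}

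\begin{cor}\label{c:count}
For $d\ge1$ and $\epsilon>0$ there is $p_1(d,\epsilon)$ such that for $p>p_1(d,\epsilon)$,
$$|X_{\kappa,w}\cap\Z^d\cap[0,H]^d|\ll H^\epsilon$$
uniformly in $\kappa$, $w$ and $H\ge1$.
\end{cor}

\begin{proof}
We cut down the dimension one step at a time, as in \cite{ELV}. Let $D=\max_{n\le d}D(n,\epsilon/d)$ and $p_1=\max(D^d,9d+18)$. Write $X=X_{\kappa,w}$.

Let $W\subset\A^d$ be an irreducible variety over $\Q_p$ of dimension $n\ge1$ and degree less than $p$. Then $\dim(X\cap W)<n$. Otherwise $X$ would contain a neighbourhood in $W(\Q_p)$ of a smooth point, and a transversal linear section through that point would contradict Proposition \ref{p:nocurve}.

Choose a dominant coordinate projection $W\to\A^n$, and apply Theorem \ref{t:CCL} to the image of $X\cap W$. These images lie in a subanalytic family because $\deg W$ is bounded. By B\'ezout's theorem, the integral points of $X\cap W$ in $[0,H]^d$ lie on $\ll H^{\epsilon/d}$ irreducible subvarieties of dimension $n-1$ and degree at most $D\deg W$.

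Start from $W=\A^d$ and repeat this $d$ times. All degrees stay at most $D^d<p$, and we end with $\ll H^\epsilon$ points.
\end{proof}

\section{Fields of rationality in the weight aspect}\label{s:growth}

\subsection{Proof of the main theorems}

\begin{lem}\label{l:weil}
Let $\beta\in\Qab$ be an algebraic integer such that $\beta\bar\beta$ is a power of $p$. If $\sigma$ lies in an inertia group at $p$, then $\sigma(\beta)/\beta$ is a root of unity.
\end{lem}

\begin{proof}
In a cyclotomic field $\sigma$ fixes every prime above $p$, so $\sigma(\beta)/\beta$ is a unit. All its complex absolute values are $1$, and Kronecker's theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:general}]
Let $p_0(A,\epsilon)$ be the maximum of $47$ and the $p_1(d,\epsilon)$ for $d\le A$. Suppose that $f$ satisfies (i) and (ii), and let $d$ be the degree of $a_p(f)$ over $\Qab$. The conjugates of $a_p(f)$ over $\Qab$ are $a_p(f_1),\dots,a_p(f_d)$, for certain conjugates $f_1=f,f_2,\dots,f_d$ of $f$. These forms all lie in $\cF_k(Np^2,\psi)$.

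By Proposition \ref{p:spectral} we can write
$$a_p(f_r)=\gamma(j_r)z_r,\qquad0\le j_r\le\kappa,\qquad\Xi_r(\kappa,j_r,z_r)=0.$$
Here $z_r\in L'$ because $2m(f_r)<p$. The tuple $(\Xi_1,\dots,\Xi_d)$ belongs to a finite set which does not depend on $k$.

Since $\psi$ is primitive at $p$, every complex absolute value of $a_p(f_r)$ is $p^{(k-1)/2}$ \cite[Thm 4.6.17]{Mi}. So Lemma \ref{l:weil} applies to $\beta=\prod_ra_p(f_r)$, which lies in $\Qab\cap L'$. It gives $\sigma_c(\beta)^M=\beta^M$ for all $c\in\mu$. By \eqref{e:gammaM}, the numbers $j_r$ and $z_{r,c}:=\sigma_c(z_r)$ satisfy \eqref{e:X} with
$$w_c=\bigl(\gamma(0)/\sigma_c\gamma(0)\bigr)^{dM}.$$
This $w$ depends only on $k$ and $d$. Thus $(j_1,\dots,j_d)$ is an integral point of $X_{\kappa,w}$ in $[0,k]^d$.

By Corollary \ref{c:count} there are $O(k^\epsilon)$ possibilities for $j_1$. Given $j_1$ and $\fm$, Proposition \ref{p:spectral} leaves at most $2m(\fm)$ values for $a_p(f)$, and at most $6m(\fm)$ newforms for each value.
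\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Take $N=q=2$ in Theorem \ref{t:general}. Condition (i) holds for every $f\in\cF_k(2p^2,\psi)^{\le A}$, since $a_p(f)\in\Q(f)$. Condition (ii) holds by Lemma \ref{l:mult}.
\end{proof}

\subsection{Concluding remarks}

Twisting by a Dirichlet character does not change degrees over $\Qab$. For even $k$, Theorem \ref{t:main} is therefore also a statement about newforms on $\Gamma_0(2p^4)$ with a prescribed principal series type at $p$.

Condition (ii) of Theorem \ref{t:general} is needed only to make the extension $\cH/\cH_0$ tame in Proposition \ref{p:nocurve}. For fixed $N$ the proof of Lemma \ref{l:mult} gives $m(\fm)=O_N(p)$. A bound $o_N(p)$ would extend Theorem \ref{t:main} to all $N$ as in Theorem \ref{t:general}.

The restriction $p>p_0(A,\epsilon)$ looks more serious. Once $d\ge p$, the contributions of $p$ conjugates can cancel in \eqref{e:upper}. In level one there is no Weil number like $a_p(f)$ to start from, and the weight aspect remains open.

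\end{document}
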